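\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\hT}{\widehat{\mathcal T}}

\begin{document}

\title[Finite blocking of geodesics]
{Finite blocking of geodesics on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Riemannian manifold is secure if the geodesics between any two of its
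points can be blocked by finitely many point obstacles. Burns and Gutkin,
and Lafont and Schmidt, conjectured that closed secure manifolds are flat.
We prove this in two settings. The first is that of real-analytic metrics
in every dimension. The second is that of smooth metrics on all surfaces,
including the sphere and the projective plane. The obstacles constrain the
first integrals of the geodesic flow, and force their invariant manifolds
to project onto totally geodesic flats.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$, and
let $g^t$ be the geodesic flow on the unit tangent bundle $\pi:T_1M\to M$.
All metrics are at least $C^\infty$. By a \emph{segment} we mean a geodesic
segment of positive length, not necessarily minimizing. We are interested
in whether finitely many point obstacles can shade one point of $M$ from
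the light emitted at another.

\begin{definition}
A pair $(x,y)\in M\times M$, with $x=y$ allowed, is \emph{secure} if some
finite subset of $M\setminus\{x,y\}$ meets every segment from $x$ to $y$.
The manifold is \emph{secure} if all pairs are secure.
\end{definition}

Closed flat manifolds are secure \cite{GS}. Burns and Gutkin \cite{BuG},
and independently Lafont and Schmidt \cite{LS}, conjectured that no other
closed manifold is. This is known for locally symmetric spaces \cite{GS},
for nonpositive curvature \cite{LS}, and for manifolds without conjugate
points if the number of obstacles is uniformly bounded \cite{BuG}. Generic
metrics are not secure \cite{GK}. For surfaces, Bangert and Gutkin
\cite{BaG} proved the following.

\begin{theorem}
A closed secure surface of positive genus is flat.
\end{theorem}

Their proof rests on minimal geodesics on the universal cover, so it does
not apply to the sphere. As far as we know, the conjecture has remained
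open for the sphere and in all dimensions $n\ge3$, even for real-analytic
metrics. Our main results are these.

\begin{theorem}
\label{analytic}
A closed real-analytic Riemannian manifold of any dimension is secure if
and only if it is flat.
\end{theorem}

\begin{theorem}
\label{surfaces}
A closed surface with a $C^\infty$ metric is secure if and only if it is
flat.
\end{theorem}

\begin{corollary}
No smooth metric on $S^2$ or $\R P^2$ is secure. No real-analytic metric on
a closed manifold with finite fundamental group is secure.
\end{corollary}

We do not settle the conjecture for non-analytic metrics in dimension
$n\ge3$. On the other hand, we prove more than is stated above. To
formulate this we need one condition.

\begin{definition}
We say that $M$ satisfies \emph{condition (C)} if any two points, distinct
or not, are joined by at most countably many segments.
\end{definition}

\begin{example}
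Secure manifolds satisfy (C), see Lemma \ref{countable}. The round sphere
does not, although almost all of its pairs are secure.
\end{example}

\begin{theorem}
\label{meagre}
Let $M$ satisfy condition (C).
\begin{enumerate}[1.]
\item If $M$ is real-analytic and not flat, then the secure pairs form a
meagre subset of $M\times M$.
\item If $M$ is a $C^\infty$ surface, then the secure pairs $(x,y)$ with
nonzero curvature at $x$ form a meagre subset of $M\times M$.
\end{enumerate}
\end{theorem}

The proof has some resemblance to Bialy's work \cite{Bi} on Kozlov's
non-integrability theorem. Bialy argues inside a single fibre of the unit
tangent bundle. He shows that the rays issuing from one point are too
numerous for a level set which is countable in that fibre, so that an
integral analytic in the momenta is constant on the whole fibre. He
combines this with the study of how invariant tori project to the base.

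Our proof has two analogous ingredients, with recurrent geodesics in place of rays.
Condition (C) resembles his countability condition. An obstacle
gives an identity which is analytic in the momenta, even for a smooth
metric, and the geodesics through one point are numerous enough to make it
hold identically. The projections of the invariant manifolds then turn out
to be totally geodesic and flat. No integrals are given in advance here. We
construct them from the closure of the orbit relation, in the spirit of
Rosenlicht's quotient theorem.

In Section \ref{blocking} we show that the obstacles can be chosen to
depend regularly on the pair of points. Section \ref{integrals} constructs
the first integrals. Section \ref{jacobi} derives the identities satisfied
by Jacobi fields along a blocked segment, and Section \ref{projections}
treats the projections of the invariant manifolds. The theorems are proved
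in Section \ref{proofs}. Section \ref{remarks} comments on the hypotheses.

\section{Blocking maps}
\label{blocking}

We write a segment as $(v,T)\in T_1M\times(0,\infty)$ and its pair of ends
as $e(v,T)=(\pi v,\pi g^Tv)$. It is \emph{nondegenerate} if its ends are
not conjugate along it, that is, if $e$ is a local diffeomorphism there.
Nondegenerate segments are open and dense.

Let $X$ generate $g^t$, and let $\cJ$ be the space of normal Jacobi fields
along a geodesic $\gamma$. For every $\tau$ we identify the tangent space
of $T_1M$ at $\dot\gamma(\tau)$ with $\R X\oplus\cJ$, so that $dg^t$ is the
identity. A field $J$ is tangent to the fibre at $\dot\gamma(\tau)$, or
\emph{vertical}, when $J(\tau)=0$. The Wronskian
$\omega(J,L)=\langle J',L\rangle-\langle J,L'\rangle$ is constant along
$\gamma$.

\begin{lemma}
\label{countable}
A secure manifold satisfies condition (C).
\end{lemma}

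\begin{proof}
Let $\iota$ be the injectivity radius. Suppose that uncountably many
segments of length at most $L$ join $x$ to $y$. Uncountably many of them
pass through the same obstacle $z$. Those which do so less than $\iota$
before their end have a common final velocity, so there are finitely many
of them. Hence uncountably many segments of length at most $L-\iota$ join
$x$ to $z$. Repeating the argument, we reach a negative length.
\end{proof}

From now on the metric is of class $C^r$, where $r=\infty$ or $r=\omega$.
\emph{We assume that (C) holds, and that the secure pairs form a non-meagre
subset of an open set $U_0\subset M\times M$.}

Let $z$ be a $C^r$ map from an open subset of $M\times M$ to $M$. A segment
is \emph{steadily blocked} by $z$ if on a neighbourhood of it there is a
$C^r$ function $t(v,T)\in(0,T)$ with $\pi g^{t}v=z(e(v,T))$.

\begin{lemma}
\label{maps}
There are a nonempty open set $U\subset U_0$ and $C^r$ maps
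$z_1,\dots,z_m:U\to M$ such that the segments steadily blocked by one of
them are dense in $e^{-1}(U)$. The partial differentials $\partial_xz_i$
and $\partial_yz_i$ may be assumed to have constant rank.
\end{lemma}

\begin{proof}
By Sard's theorem the critical values of $e$ form a $\sigma$-compact null
set, which is meagre. Let $(x,y)$ be a secure regular value with $x\ne y$.
Call a segment from $x$ to $y$ primitive if it avoids $x$ and $y$ at
interior times. Every segment from $x$ to $y$ contains a primitive one, so
it suffices to block these. Two different primitive segments are nowhere
tangent. An obstacle lying on just one primitive segment can be replaced by
the midpoint of that segment. So we may assume that each obstacle is either
the midpoint of a nondegenerate segment or a non-tangential crossing of two
such segments.

Each such point extends to a $C^r$ map near $(x,y)$. We continue the
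segments by the inverse function theorem. Then we take the midpoint, or the
point of the first segment at which the distance to the second has its
local minimum. Countably many of these maps suffice for all $(x,y)$.
Indeed, consider pairs of nondegenerate segments with common ends, marked
by a nondegenerate critical point of the squared distance between two short
nearby arcs of them. They form a second countable manifold, which projects
to $M\times M$ by a local diffeomorphism. The same is true for single
nondegenerate segments.

Since the secure pairs are not meagre in $U_0$, there are finitely many of
these maps, $z_1,\dots,z_m$, whose values form a blocking set for a dense
set of pairs in some nonempty open $U\subset U_0$. Shrink $U$ so that
$z_i(x,y)\ne x,y$ on $U$ and the ranks are constant. The segments which
pass through one of the points $z_i(e(v,T))$ form a closed subset of
$e^{-1}(U)$. This subset is dense, because $e$ is open at nondegenerate
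segments. So it is all of $e^{-1}(U)$.

A given segment meets its obstacles at finitely many times. A nearby
segment can meet its obstacles only near these times, and there the time of
closest approach is a $C^r$ function. Thus a neighbourhood of the given
segment is covered by finitely many closed sets, on each of which one $C^r$
time function works. The union of their interiors is dense.
\end{proof}

Let $\gamma|_{[s,T]}$ be steadily blocked by $z=z_i$, at the time
$t=t(s,T)$ on $\gamma$. We shall use the notation
\begin{gather*}
x=\gamma(s),\quad y=\gamma(T),\quad
v=\dot\gamma(s),\quad u=\dot\gamma(t),\quad w=\dot\gamma(T),\\
A=\partial_xz(x,y),\quad B=\partial_yz(x,y),\quad
\alpha=\partial_st,\quad\beta=\partial_Tt .
\end{gather*}
Let $a:v^\perp\to u^\perp$ and $b:w^\perp\to u^\perp$ be $A$ and $B$
followed by orthogonal projection. Varying the segment, we get
\begin{equation}
\label{basic}
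Av=\alpha u,\qquad Bw=\beta u,\qquad
J(t)=aJ(s)+bJ(T)\quad(J\in\cJ).
\end{equation}
For a nondegenerate segment, $b$ is therefore invertible exactly when $t$
is not conjugate to $s$. Likewise $a$ is invertible exactly when $t$ is not
conjugate to $T$.

\begin{lemma}
\label{types}
There is a dense set of nondegenerate segments in $e^{-1}(U)$, each
steadily blocked by some $z_i$ in such a way that one of the following
holds for it and for all nearby segments:
\begin{enumerate}[(i)]
\item $A$ and $B$ are invertible;
\item $\ker B=\R w$;
\item $\ker A=\R v$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a dense set of segments, each of $\alpha,\beta$ is either nonzero or
vanishes identically nearby.

Suppose $\beta$ vanishes identically. For fixed $x$ the obstacle is then a
function of $v\in\pi^{-1}(x)$ alone, and the rank of this function equals
the constant rank of $B$. If the rank were less than $n-1$, a continuum of
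segments would join $x$ to one point, against (C). This gives (ii). In the
same way $\alpha\equiv0$ gives (iii).

Suppose $\alpha\beta\ne0$. Conjugate points are isolated and $t$ moves with
$T$, so $b$ is invertible for some nearby segment. Then so is $B$, which
has constant rank. The same applies to $A$.
\end{proof}

\section{Recurrence and first integrals}
\label{integrals}

A vector $v$ is \emph{recurrent} if $g^{T_k}v\to v$ for some
$T_k\to+\infty$. By Poincar\'e's theorem almost all vectors are recurrent.
Call $(v,g^Tv)$ an \emph{orbit pair}, and let $\cR\subset T_1M\times T_1M$
be the closure of the set of orbit pairs. It is invariant under all maps
$g^s\times g^T$. By recurrence, the orbit pairs with $T>0$ are dense in it.

For $p\in\cR$ let $T_p\cR$ be the common kernel of the differentials at $p$
of all germs of $C^r$ functions vanishing on $\cR$. Its dimension is upper
semicontinuous. By definition, $C^r$ identities on $\cR$ may be
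differentiated along $T\cR$. Also, the differential of a local $C^r$ map
which sends $\cR$ into $\cR$ sends $T\cR$ into $T\cR$.

Since $\cR$ contains the diagonal,
$$T_{(v,v)}\cR=\{(\xi,\eta):\eta-\xi\in\hT_v\}$$
for a subspace $\hT_v$ which contains $X$. These subspaces are invariant
under the flow. Write $\hT=\R X\oplus\cT$ with $\cT\subset\cJ$. At an orbit
pair, $T\cR$ is spanned by $(X,0)$, $(0,X)$ and the pairs of Jacobi fields
$(J_1,J_3)$ with $J_1-J_3\in\cT$.

Let $d$ be the least value of $\dim\cT$ on the initial vectors of segments
with ends in $U$. Let $\cO$ be the union of the orbits of those initial
vectors at which it is attained. Then $\cO$ is open and invariant, and
$\dim\cT=d$ on $\cO$.

\begin{lemma}
\label{identity}
Let $p\in\cO\times\cO$ be an orbit pair. Near $p$, the set $\cR$ lies in a
$C^r$ submanifold $\cN$ of dimension $2n+d$, and $T\cN=T\cR$ at all orbit
pairs. If a $C^r$ function vanishes on $\cR$ near $p$, then its restriction
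to $\cN$ vanishes to infinite order at $p$. If $r=\omega$, this restriction
is zero near $p$.
\end{lemma}

\begin{proof}
Define $\cN$ by functions vanishing on $\cR$ whose differentials are
independent and cut out $T_p\cR$. At nearby orbit pairs $T\cR\subset T\cN$,
and the dimensions agree. If $\varphi$ vanishes on $\cR$ and $Z$ is a
vector field tangent to $\cN$, then $Z\varphi$ vanishes at orbit pairs, and
hence on $\cR$. Now use induction on the order of the derivative.
\end{proof}

\begin{lemma}
\label{positive}
We have $d\ge1$.
\end{lemma}

\begin{proof}
Suppose $d=0$, and let $v\in\cO$. By dimension, $\cN$ coincides near
$(v,v)$ with the set of pairs $(v',g^\tau v')$ with $\tau$ small. So every
recurrent vector near $v$ is periodic. By Fubini's theorem some fibre
contains uncountably many periodic vectors, against (C).
\end{proof}

\begin{lemma}
\label{first}
Let $r=\omega$. Every $v\in\cO$ has a neighbourhood $W$ with an analytic
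submersion $I:W\to\R^{2n-2-d}$ such that $\ker dI=\hT$, and
$I(g^Tv')=I(v')$ whenever $v'$ and $g^Tv'$ lie in $W$. Near $(v,v)$ we have
$\cN=\{(v',w'):I(v')=I(w')\}$.
\end{lemma}

\begin{proof}
The distribution $\hT$ is analytic, since it is read off from $T\cN$ along
the diagonal. The inclusion $0\oplus\hT_{w'}\subset T_{(v',w')}\cN$ holds
at orbit pairs, and so on $\cN$ by Lemma \ref{identity}. Thus the slice
$\{w':(v',w')\in\cN\}$, which has dimension $d+1$ and contains $v'$, is an
integral manifold of $\hT$. So $\hT$ is integrable. Let $I$ be a submersion
defining the foliation near $v$. The description of $\cN$ follows, and
$\cN$ contains all orbit pairs close to $(v,v)$.
\end{proof}

We call the level sets of $I$ \emph{plaques}.

\section{Jacobi fields along blocked segments}
\label{jacobi}

Let $\cR'$ be the part of $\cR\cap(\cO\times\cO)$ lying over $U$. It is
nonempty and open in $\cR$. The pairs $(v,w)$ of end velocities of the
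segments of Lemma \ref{types} are dense in it. Sort these segments into
finitely many open classes, according to the map $z_i$, the alternative
(i)--(iii), and, in case (i), the signs $\epsilon_1,\epsilon_2$ of
$\alpha,\beta$. The pairs coming from one class are dense in a nonempty
open subset $\cR''$ of $\cR'$. We fix this class and its map $z$.

\begin{definition}
A segment is \emph{good} if it belongs to the chosen class and
$(v,w)\in\cR''$. We then call $(v,w)$ a \emph{good pair}.
\end{definition}

Good segments form a nonempty open set, and good pairs are dense in
$\cR''$. For a good segment $\gamma|_{[s,T]}$ and $K\in\cT$, define
$J_1,J_3\in\cJ$ by
$$J_1(s)=0,\qquad J_1(T)=K(T),\qquad J_3=J_1-K,$$
and put $v_K=J_1'(s)$, $w_K=J_3'(T)$. The pairs $(J_1,J_3)$ make up the
kernel of $d(\pi\times\pi)$ on $T\cN$. This kernel has dimension $d$, so
$\pi\times\pi$ is a submersion on $\cN$ near $(v,w)$.

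\begin{lemma}
Good segments satisfy alternative (i).
\end{lemma}

\begin{proof}
In case (ii) we have $Bw=0$ on $\cR''$. Differentiating along $(J_1,J_3)$
gives $Bw_K=0$. Since $w_K\perp w$, we get $w_K=0$, so $J_3=0$ and
$K(s)=0$. The same holds for all nearby $s$, so $K=0$. This contradicts
$d\ge1$. Case (iii) is symmetric.
\end{proof}

For any two unit vectors $v,w$ with $(\pi v,\pi w)\in U$ put
$$\Psi(v,w)=\epsilon_1\frac{Av}{|Av|}\in T_1M,\qquad
\alpha=\epsilon_1|Av|,\qquad\beta=\epsilon_2|Bw|.$$
At good pairs $\Psi=u$, and $\alpha,\beta$ have their former meaning. By
continuity, the following relations hold on all of $\cR''$:
\begin{equation}
\label{psi}
\Psi=\epsilon_2\frac{Bw}{|Bw|},\quad (v,\Psi)\in\cR,\quad
d\Psi(X,0)=\alpha X,\quad d\Psi(0,X)=\beta X .
\end{equation}

\begin{theorem}
\label{rho}
Let $\gamma|_{[s,T]}$ be good. There is a linear map $\rho:\cT\to\cT$,
unchanged by small variations of $s$ and $T$, with the following
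properties.
\begin{enumerate}[1.]
\item For $K\in\cT$ we have $aK(s)=(K-\rho K)(t)$, and the field
$J_2=J_1-\rho K$ vanishes at $t$.
\item Put $u_K=J_2'(t)$. Then
\begin{equation}
\label{four}
av_K=\alpha u_K,\quad bw_K=\beta u_K,\quad
a^*u_K=v_{K-\rho K},\quad b^*u_K=w_{\rho K}.
\end{equation}
The maps sending $K$ to $v_K$, $u_K$, $w_K$ and $K(s)$ are injective.
\item The map $\rho$ is diagonalizable over $\R$. Its eigenvalues $\mu$
satisfy $\mu\beta>0$ and $(1-\mu)\alpha>0$.
\item For $\xi=u_K$ we have
\begin{equation}
\label{roots}
\epsilon_1|A^{-1}u|\,|A^*\xi|^2+\epsilon_2|B^{-1}u|\,|B^*\xi|^2
=|u|\,|\xi|^2 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
Nearby segments are good, so $d\Psi(J,J)=J$ modulo $X$ for all $J\in\cJ$.
The map $(v,w)\mapsto(v,\Psi)$ sends $\cR''$ into $\cR$. Hence, for
$K\in\cT$, we have $d\Psi(0,K)=\rho K$ modulo $X$, where $\rho K\in\cT$.

Integrate the last two relations of \eqref{psi}. For small $s_1,s_2$ and
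for $(v',w')\in\cR$ near $(v,w)$ we obtain
$$\Psi(g^{s_1}v',g^{s_2}w')=g^{\sigma}\Psi(v',w'),$$
where $\sigma$ is a $C^r$ function of all the variables. Differentiating
along $T\cR$ shows that $\rho$ does not depend on $s$ and $T$.

Since $\pi\Psi=z$, we have $(\rho K)(t)=bK(T)$. With \eqref{basic} this
gives $aK(s)=(K-\rho K)(t)$. Next, $d\Psi(J_1,J_3)=J_2$ modulo $X$. This
variation does not move $x$ and $y$, so it does not move $z$, and
$J_2(t)=0$. Differentiating the two formulas for $\Psi$ with $A,B$ fixed
gives the first two relations of \eqref{four}.

Now $J_2$ is the sum of the field $J_1$ belonging to $K-\rho K$ and the
field $J_3$ belonging to $\rho K$. So for every $J\in\cJ$,
$$\langle v_{K-\rho K},J(s)\rangle+\langle w_{\rho K},J(T)\rangle
=\omega(J_2,J)=\langle u_K,aJ(s)+bJ(T)\rangle .$$
As $J(s)$ and $J(T)$ are arbitrary, the other two relations follow. If one
of $v_K,u_K,w_K$ vanishes, then all do, and $K=J_1-J_3=0$. If $K(s)=0$,
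then $J_3$ vanishes at both ends, so $w_K=0$.

By \eqref{four},
$$aa^*u_K=\alpha\,u_{K-\rho K},\qquad bb^*u_K=\beta\,u_{\rho K}.$$
Thus $\alpha(1-\rho)$ and $\beta\rho$ are conjugate to restrictions of
positive self-adjoint operators, which proves 3. We also get
$\alpha^{-1}|a^*\xi|^2+\beta^{-1}|b^*\xi|^2=|\xi|^2$ for $\xi=u_K$. This is
\eqref{roots}. Indeed, by \eqref{basic} we have
$\alpha^{-1}=\epsilon_1|A^{-1}u|$ and $\beta^{-1}=\epsilon_2|B^{-1}u|$, and
$a^*\xi=A^*\xi$, $b^*\xi=B^*\xi$ for $\xi\perp u$.
\end{proof}

In particular $d\le n-1$, and $\hT_v$ contains no nonzero vertical vector.
So
$$\Pi(v)=d\pi(\hT_v)=\R v\oplus\{K(s):K\in\cT\}$$
is a subspace of $T_xM$ of dimension $d+1$.

\section{Projections of the plaques}
\label{projections}

In this section $r=\omega$. If $\beta<0$, then $\mu<0$ and $\alpha>0$ by
Theorem \ref{rho}. Reversing all segments exchanges $\alpha$ and $\beta$.
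So we may assume that $\beta>0$. Then every eigenvalue of $\rho$ satisfies
$\mu>0$ and $\mu\ne1$.

We take $s=0$. For $\tau$ not conjugate to $0$, let $F_\tau K$ be the
Jacobi field which vanishes at $0$ and equals $K(\tau)$ at $\tau$. Put
$$\cV_v=\{J\in\cJ:\ J(0)=0,\ J'(0)\in\Pi(v)\}.$$
This is the tangent space at $v$ to the unit sphere of $\Pi(v)$. The next
theorem is the heart of the analytic case.

\begin{theorem}
\label{constant}
Let $(v,T)$ be a good segment with $v$ recurrent. Then
$F_\tau\cT\subset\cV_v$ for all $\tau>0$ not conjugate to $0$, with
equality outside a discrete set of $\tau$.
\end{theorem}

\begin{proof}
The map $F_\tau$ is meromorphic in $\tau$, and it is injective at $\tau=T$.
So $V(\tau)=F_\tau\cT$ extends to an analytic curve in the Grassmannian of
$d$-planes in $\{J:J(0)=0\}$. Since $\tau(F_\tau K)'(0)\to K(0)$ as
$\tau\to0$, we have $V(0)=\cV_v$. We must show that $V$ is constant. Assume
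it is not. After moving $T$ slightly, $V'(T)\ne0$.

\emph{Step 1. Recurrence.} Let $g^{T_k}v\to v$ with $T_k\to+\infty$, and
let $\Theta$ be a small compact interval around $T$. Near $(v,g^Tv)$ the
kernel of $d(\pi\times\pi)$ is an analytic subbundle of $T\cN$, and it
projects injectively to both factors. At an orbit pair $(v,g^\tau v)$ with
$\tau$ not conjugate to $0$, it consists of the pairs
$(F_\tau K,F_\tau K-K)$. For large $k$ this applies to $\tau\in\Theta+T_k$.
We draw two conclusions.
\begin{enumerate}[(a)]
\item $V(\,\cdot+T_k)\to V$ in $C^1(\Theta)$.
\item For $K\ne0$, the ratio $|(F_\tau K-K)'(\tau)|/|(F_\tau K)'(0)|$ stays
between two positive constants on all the intervals $\Theta+T_k$ with $k$
large.
\end{enumerate}

\emph{Step 2. A monotone coordinate.} Fix an eigenvector $K$ of $\rho$ with
eigenvalue $\mu$. Put
$$L_\tau=F_\tau K-K,\qquad
\Gamma(\tau)=\omega(F_\tau K,K)=\omega(L_\tau,K).$$
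The field $G=\partial_\tau F_\tau K$ satisfies $G(0)=0$ and
$G(\tau)=-L_\tau'(\tau)$. Since $\omega(G,F_\tau K)=0$, we get
\begin{equation}
\label{gamma}
\Gamma'(\tau)=-\omega(G,L_\tau)=-|L_\tau'(\tau)|^2 .
\end{equation}
The meromorphic $\cJ$-valued function $L_\tau$ has no zeros, because
$L_\tau(0)=-K(0)\ne0$. Let $p\ge0$ be the order of its pole at some point.
Since $L_\tau(\tau)=0$, formula \eqref{gamma} shows that $\Gamma'$ has a
pole of order exactly $2p$ there. But $\Gamma$ has a pole of order at most
$p$, so $p\le1$. Thus $\Gamma'<0$ where $\Gamma$ is finite, and all poles
of $\Gamma$ are simple. So $\Gamma:(0,\infty)\to\R P^1$ is an analytic
local diffeomorphism.

\emph{Step 3. Continuation of the blocking time.} Let $t(\tau)<\tau$ be the
blocking time of $\gamma|_{[0,\tau]}$, for $\tau$ near $T$. The relation
$J_2(t)=0$ of Theorem \ref{rho} says that $F_\tau=F_{t(\tau)}\,\rho$. Hence
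\begin{equation}
\label{selfsimilar}
F_\tau K=\mu F_{t(\tau)}K,\qquad
\Gamma(\tau)=\mu\,\Gamma(t(\tau)),\qquad
V(\tau)=V(t(\tau)).
\end{equation}
By Step 2, the middle equation continues $t$ as an analytic function with
$t'>0$ for increasing $\tau$, as long as $t$ stays bounded. The identities
\eqref{selfsimilar} persist by analyticity.

Suppose $t$ reaches a first fixed point $T^*>T$. Then the points
$t^{-j}(T)$ increase to $T^*$, and $V$ takes the same value at all of them.
So $V$ is constant, against our assumption. Therefore $t$ is defined on
$[T,\infty)$, and $t(\tau)<\tau$ there. If $t$ were bounded, $V$ would have
a limit at $+\infty$, against (a). So $t$ is a diffeomorphism of
$[T,\infty)$ onto $[t(T),\infty)$ without fixed points.

\emph{Step 4. Scaling.} Give the Grassmannian an analytic metric, and put
$$f(\tau)=\frac{|\Gamma'(\tau)|}{|(F_\tau K)'(0)|^2\;|V'(\tau)|}.$$
This function is continuous and positive outside a discrete set. By
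\eqref{selfsimilar}, the map $t$ preserves the measure
$\ell=|V'|\,d\tau$, and
$$f(t(\tau))=\mu f(\tau).$$
By (a), (b) and \eqref{gamma}, on the intervals $\Theta+T_k$ the function
$f$ stays between two positive constants, and their $\ell$-measure is
bounded away from zero.

The interval $D=[t(T),T)$ and its preimages under the iterates of $t$ cover
$[t(T),\infty)$. The interval $\Theta+T_k$ either contains one of these
preimages or meets at most two of them. So some iterate $t^{j_k}$, with
$j_k\to\infty$, maps a part of it onto a subset of $D$ whose $\ell$-measure
is bounded away from zero. On this subset $f$ is comparable to $\mu^{j_k}$,
which tends to $0$ or to $\infty$. But the $\ell$-measure of the part of
$D$ where $f\notin[\delta,1/\delta]$ tends to zero with $\delta$. This is a
contradiction.
\end{proof}

Fix a good segment $(v_0,T_0)$. Let $W$ be a small neighbourhood of $v_0$
as in Lemma \ref{first}, such that $(v,T_0)$ is good for all $v\in W$. On
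$W$ the spaces $\Pi(v)$ and $\cV_v$ depend analytically on $v$, and the
plaques project diffeomorphically to submanifolds tangent to $\Pi$.

Let $v\in W$ be recurrent, and let $\tau>0$ with $g^\tau v\in W$. By the
theorem and by continuity,
\begin{equation}
\label{tangent}
J(\tau)\in\Pi(g^\tau v)\qquad\text{for all }J\in\cV_v .
\end{equation}

\begin{corollary}
\label{geodesic}
After shrinking $W$, the projection $\cF$ of the plaque through any
$v\in W$ is totally geodesic. The plaques through the unit vectors of
$\Pi(v)$ close to $v$ have the same projection $\cF$ near $\pi v$. In
particular $\Pi(v')=\Pi(v)$ for these vectors $v'$.
\end{corollary}

\begin{proof}
Let $v,\tau,J$ be as in \eqref{tangent}. Choose $K\in\cT$ with
$K(\tau)=J(\tau)$. The field $J-K$ vanishes at $\tau$, and it lies in $\Pi$
at all nearby times. So its derivative at $\tau$ lies in $\Pi(g^\tau v)$.
In other words, $dg^\tau\cV_v\subset\cV_{g^\tau v}+\cT$. Since
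$I\circ g^\tau=I$ near $v$, we obtain $dI(\cV_v)=dI(\cV_{g^\tau v})$.

Such pairs $(v,g^\tau v)$ are dense in $\cR\cap(W\times W)$. By Lemmas
\ref{identity} and \ref{first}, the space $dI(\cV_v)$ depends only on
$I(v)$, once $W$ is small enough. Hence $\cV$ is spanned by $d$ vector
fields which project to vector fields on $I(W)$. Their flows send plaques
to plaques, and they do not move base points.

Composing these flows, we get a $d$-dimensional family of unit vectors at
$\pi v$ whose plaques project locally to $\cF$. These vectors are tangent
to $\cF$, so they fill a neighbourhood of $v$ in the unit sphere of
$\Pi(v)$. Their geodesics stay in $\cF$ for a short time. So the second
fundamental form of $\cF$ at $\pi v$ vanishes on an open cone, and hence is
zero. This applies at every point of the plaque.
\end{proof}

\section{Proof of the main theorems}
\label{proofs}

Flat closed manifolds are secure by \cite{GS}. So Theorems \ref{analytic}
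and \ref{surfaces} follow from Lemma \ref{countable}, Theorem \ref{meagre}
and Baire's theorem. Both parts of Theorem \ref{meagre} use the following
lemma, which we prove at the end of the section.

\begin{lemma}
\label{similar}
Let $\gamma|_{[s,T]}$ be good, with $v_K\in\Pi(v)$ for all $K\in\cT$.
Suppose that \eqref{roots} remains true when $u$ is replaced by any nearby
vector $p\in A\Pi(v)$ and $\xi$ by any vector of $A\Pi(v)$ orthogonal to
$p$. Then $\rho$ is a multiple of the identity, and $|K(t)|=|K(s)|$ for all
$K\in\cT$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{meagre}, part 2]
Let $U_0$ be the set of pairs $(x,y)$ with nonzero curvature at $x$.
Suppose that the secure pairs in $U_0$ are not meagre. Then Sections
\ref{blocking}--\ref{jacobi} apply with $r=\infty$. We have $d=1$ and
$\Pi(v)=T_xM$.

Take a good segment. Evaluate the difference of the two sides of
\eqref{roots} at $u=\Psi$, with $\xi$ a unit normal to $\Psi$. This is a
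smooth function which vanishes at good pairs, and so on $\cR''$. By Lemma
\ref{identity} it vanishes to infinite order at $(v,w)$ along the fibre of
$\cN$ over $(x,y)$. That fibre is a curve. It is parametrized by its first
component $v'\in\pi^{-1}(x)$, because $v_K\ne0$ for $K\ne0$. With $x,y$
fixed, our function depends only on $v'$, and it does so analytically. So
it vanishes identically, and Lemma \ref{similar} applies.

Thus $|K(t)|=|K(s)|\ne0$ for a nonzero $K\in\cT$ and all nearby $(s,T)$.
Since $\beta\ne0$, we can vary $s$ while keeping $t$ fixed. So the normal
Jacobi field $K$ has constant nonzero length near $s$. Then the curvature
vanishes at $x$, which contradicts $(x,y)\in U_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{meagre}, part 1]
Suppose that the secure pairs are not meagre in $U_0=M\times M$. We use the
set $W$ of Section \ref{projections}, and show that $M$ is flat.

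\emph{The fields of $\cT$ are parallel.} Take a good segment $(v,T)$ with
$v\in W$ recurrent. Consider two statements about a point $(v',w')$ of
$\cN$ near $(v,w)$.
\begin{enumerate}[(a)]
\item The kernel of $d(\pi\times\pi)$ on $T\cN$ projects isomorphically
onto $\cV_{v'}$.
\item Identity \eqref{roots} holds for $u=\Psi(v',w')$ and all
$\xi\in A\Pi(v')$ orthogonal to $u$.
\end{enumerate}
By Theorems \ref{rho} and \ref{constant}, both hold at good pairs with
recurrent $v'$, and these are dense in $\cR''$. Near $(v,w)$ both are
expressed by analytic equations. By Lemma \ref{identity} they hold on
$\cN$.

By (a) and Corollary \ref{geodesic}, the fibre of $\cN$ over $(x,y)$
projects onto a neighbourhood of $v$ in the unit sphere of $\Pi(v)$, and
$\Pi(v')=\Pi(v)$ there. By (b), Lemma \ref{similar} applies. So
$\rho=\mu\cdot\mathrm{id}$ and $|K(t)|=|K(0)|$. Varying $T$ moves $t$. By
analyticity, every $K\in\cT$ has constant length.

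Let $K,\tilde K\in\cT$, with associated fields $J_i,\tilde J_i$. We have
$\omega(J_i,\tilde J_i)=0$ for $i=1,2,3$, and $J_2=(1-\mu)J_1+\mu J_3$.
Therefore
$$0=\omega(J_2,\tilde J_2)=-\mu(1-\mu)\,\omega(K,\tilde K).$$
So $\langle K',\tilde K\rangle$ is symmetric in $K,\tilde K$. It is also
skew, because lengths are constant. Hence it is zero. But
$K'(0)\in\Pi(v)\cap v^\perp$, since $\cF$ is totally geodesic. Thus
$K'(0)=0$. By continuity this holds at every $v\in W$.

\emph{The case $d=n-1$.} The Jacobi equation gives $R(\cdot,v)v=0$ for all
$v\in W$. By analyticity $M$ is flat.

\emph{The case $d<n-1$.} We show that it is impossible. Each plaque is now
a parallel vector field along its projection $\cF$. By Corollary
\ref{geodesic}, $\cF$ carries $d+1$ independent parallel fields, so it is
flat. Let $v\in W$ and $x=\pi v$. The restriction $\phi$ of $\exp_x$ to
$\Pi(v)$ is a totally geodesic isometric immersion near $0$. By analyticity
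it is one on all of $\Pi(v)$.

Let $v$ be recurrent, and take a large $T$ with $g^Tv$ close to $v$. By
Lemma \ref{first}, $g^Tv$ lies in the plaque of $v$. So
$\phi(Tv)=\phi(\eta)$ for a small $\eta\in\Pi(v)$. The images of $d\phi$ at
$\eta$ and at $Tv$ both equal $\Pi(g^Tv)$, the latter by \eqref{tangent}. A
geodesic of length $|\eta|$ tangent to this subspace leads from
$\phi(\eta)$ to $x$. Hence
$$\phi(Tv+\eta')=x\qquad\text{for some }\eta'\in\Pi(v)
\text{ with }|\eta'|=|\eta| .$$
We have found a segment from $x$ to $x$ whose initial vector $v'$ lies in
$\Pi(v)$ and is as close to $v$ as we wish. By Corollary \ref{geodesic},
$v\in\Pi(v')$.

By condition (C), there are only countably many such $v'$ at $x$. So the
recurrent vectors of $W\cap\pi^{-1}(x)$ lie in countably many subspaces of
dimension $d+1<n$, and they form a null set in the fibre. This holds for
every $x$, which contradicts Poincar\'e's recurrence theorem.
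\end{proof}

\begin{proof}[Proof of Lemma \ref{similar}]
Take any $2$-plane in $A\Pi(v)$ containing $u$. For $p$ in this plane, let
$\xi$ be $p$ turned by a right angle. The hypothesis becomes
$$\epsilon_1r_1\sqrt{q_1}+\epsilon_2r_2\sqrt{q_2}=q_0\sqrt{q_0}$$
near $u$. Here $q_0=|p|^2$, $q_1=|A^{-1}p|^2$, $q_2=|B^{-1}p|^2$, and
$r_1,r_2$ are positive definite quadratic forms in $p$.

Continue this identity analytically to complex $p$. Each $q_i$ has two
simple conjugate zeros on the projective line, and two of these forms share
a zero only if they are proportional. Going around a zero of $q_0$ changes
the sign of the right side. So one of $q_1,q_2$ is proportional to $q_0$.
If the other were not, going around one of its zeros would change the sign
of a single nonzero term. So both are proportional to $q_0$.

These planes cover $A\Pi(v)$. Hence $A$ restricted to $\Pi(v)$ is a
similarity, with ratio $|Av|=|\alpha|$. In particular $a=A$ on
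$\Pi(v)\cap v^\perp$.

Let $K$ be an eigenvector of $\rho$ with eigenvalue $\mu$. By \eqref{four}
we have $|u_K|=|v_K|$, and
$$\alpha|u_K|^2=\langle av_K,u_K\rangle=(1-\mu)|v_K|^2 .$$
So $\mu=1-\alpha$. Since $\rho$ is diagonalizable,
$\rho=(1-\alpha)\,\mathrm{id}$. Theorem \ref{rho} now gives
$aK(s)=\alpha K(t)$ for all $K\in\cT$, and so $|K(s)|=|K(t)|$.
\end{proof}

\section{Remarks on the hypotheses}
\label{remarks}

Condition (C) cannot be dropped from Theorem \ref{meagre}. In the product
of a round sphere and a circle, all segments between two generic points lie
in one flat torus, so generic pairs are secure. This manifold has $d=1$ and
$n=3$, and it fails to be secure because of the families of loops found at
the end of the proof of part 1.

Sections \ref{blocking}--\ref{jacobi}, apart from Lemma \ref{first}, hold
for smooth metrics in every dimension. The main use of analyticity is in
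Theorem \ref{constant}, where the relation between $F_\tau$ and
$F_{t(\tau)}$ is continued along the whole geodesic. On a surface that
theorem is not needed, because $\Pi(v)$ is the whole tangent plane. We do
not know a substitute for it when the metric is only smooth and
$1\le d\le n-2$.

\end{document}
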